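\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{Universal optimality of regular polygons with many sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $N_0$ such that, for all $N\ge N_0$ and all $\alpha>0$, the regular $N$-gon is the only maximizer of
$$\int_P\int_P e^{-\alpha|x-x'|^2}\,dx\,dx'$$
among simple polygons $P$, convex or not, with given area and at most $N$ sides. Since $N_0$ does not depend on $\alpha$, the regular $N$-gon also maximizes every Riesz energy and minimizes every fractional perimeter. This settles these isoperimetric problems, previously solved for $N=3,4$, for all but finitely many $N$. The proof reduces them to a question about sums of shifted theta functions.
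\end{abstract}

\subjclass[2020]{49Q10, 52A40, 42A05}
\keywords{fractional perimeter, Gaussian, regular polygon, Riesz energy}
\maketitle

\section{Introduction and main result}
Fix $\alpha>0$. Which polygon $P$ with $N$ sides and prescribed area makes
\begin{equation}\label{gauss}
\int_P\int_P e^{-\alpha|x-x'|^2}\,dx\,dx'
\end{equation}
as large as possible? Up to a constant, this is the heat left in $P$ at time $1/(4\alpha)$ if the initial temperature in the plane is $\one_P$. Among all sets the disc is best, by the Riesz rearrangement inequality. Among polygons one expects the regular one. Bonacini, Cristoferi and Topaloglu \cite{BCT} proved this for $N=3,4$ and a class of decreasing kernels, with the Riesz kernels as the model case, and conjectured it for every $N$.

We approach the question through the work of Faulhuber and Steinerberger \cite{FS}, who asked how close to constant a sum of $n$ translates of the theta function
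$$\vartheta_\sigma(x)=\sum_{k\in\Z}e^{-\sigma k^2}e^{ikx},\qquad x\in\T=\R/2\pi\Z,$$
can be. A good polygon is close to a disc, and its curvature is a sum of point masses. To second order, its loss in \eqref{gauss} measures how far this curvature, smoothed by $\vartheta_\sigma$, is from constant. The masses need not be equal, and reflex vertices carry negative ones. The one-dimensional fact we need is therefore the following.

\begin{prop}[Weighted form of Cohn and Kumar \cite{CK}]\label{model}
Let $\sigma>0$ and $n\ge3$. Let $\mu$ be a real measure on $\T$ with $\wh\mu(0)=1$ whose positive part is supported on at most $n$ points. Then
$$\sum_{k\ne0}e^{-\sigma k^2}|\wh\mu(k)|^2\ \ge\ \sum_{k\neq0}e^{-\sigma n^2k^2},$$
which is the value for $n$ equispaced points of equal mass.
\end{prop}

This combines known ideas. We prove it in \S\ref{sec:model}, along with two refinements that allow us to return to the plane. Our main result is proved in \S\ref{sec:main}.

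\begin{thm}[Main Result]
There is an absolute constant $N_0$ such that for all $N\ge N_0$ and all $\alpha>0$, among all simple polygons of given area with at most $N$ sides,
$$\int_P\int_P e^{-\alpha|x-x'|^2}\,dx\,dx'\qquad\text{is maximized}$$
if and only if $P$ is a regular $N$-gon.
\end{thm}

The threshold is the same for all $\alpha$, so we may integrate in $\alpha$.

\begin{corollary}\label{cor}
Let $N\ge N_0$. In the same class, the regular $N$-gon uniquely maximizes the Riesz energies $\int_P\int_P|x-x'|^{-s}$, $0<s<2$, and uniquely minimizes the fractional perimeters
$$\int_P\int_{\R^2\setminus P}\frac{dx\,dx'}{|x-x'|^{2+s}},\qquad 0<s<1.$$
It also uniquely minimizes $\int_P\int_P\log|x-x'|$ and $\int_P\int_P|x-x'|^s$, $0<s<2$.
\end{corollary}
\begin{proof}
Negative powers of $r$ are positive mixtures of the functions $e^{-\alpha r^2}$. The integral of $e^{-\alpha|x-x'|^2}$ over $P\times(\R^2\setminus P)$ is $\pi|P|/\alpha$ minus \eqref{gauss}. Finally, $2\log r=\int_0^\infty(e^{-\alpha}-e^{-\alpha r^2})\,d\alpha/\alpha$ and $r^s=c_s\int_0^\infty(1-e^{-\alpha r^2})\alpha^{-1-s/2}\,d\alpha$ with $c_s>0$.
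\end{proof}

The same argument covers every nonconstant, locally integrable, completely monotone function of squared distance. This is universal optimality in the sense of \cite{CK}. The proof has to deal with three difficulties.
\begin{enumerate}[(a)]
\item The Gaussian may be much wider or much narrower than a side.
\item A nonconvex polygon can have thin slits and spikes that cost almost nothing, so we cannot pass to its convex hull.
\item Giving up one vertex changes the loss against the disc only by a factor $1+O(1/N)$. All relative errors must therefore be $o(1/N)$.
\end{enumerate}
We do not compute $N_0$, and the range $5\le N<N_0$ remains open (see \S\ref{sec:small}).

\section{Related results}
\subsection{Nonlocal isoperimetry for polygons}
The proof in \cite{BCT} uses Steiner symmetrization, which in general adds sides once $N\ge5$. Bogosel, Bucur and Fragal\`a \cite{BBF} proved a polygonal Hardy--Littlewood inequality for all $N$. For double integrals such as \eqref{gauss}, they showed that the regular polygon is optimal for certain special kernels and fails to be optimal for other nonincreasing ones. Some hypothesis beyond monotonicity is thus needed. We know of no earlier result that identifies the optimal $N$-gon for the Riesz energies or the fractional perimeters for any $N\ge5$.

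\subsection{The P\'olya--Szeg\H o conjectures}
The corresponding local problems were solved very recently. Wang \cite{Wang} and Li \cite{Li} proved the polygonal Faber--Krahn inequality, and Wang \cite{Wang} and Bogosel, Bucur and Fragal\`a \cite{BBF2} proved the polygonal Saint-Venant inequality. Closest to our method is the earlier paper of Cheng, Gui, Hu and Li \cite{CGHL} on the first eigenvalue of convex polygons with many sides. They prove a Fourier inequality for the measure of exterior angles, and use cyclic symmetry and material coordinates to bound the nonlinear error by the defect in that inequality. Our last step, \S\ref{sec:final}, follows the same pattern.

\subsection{Equispaced points}
Faulhuber and Steinerberger \cite{FS} showed that equispaced points maximize the minimum of a sum of $n$ shifted theta functions when $n$ is large in terms of $\sigma$. In their argument, comparison with equispaced points forces the low Fourier coefficients to be small, the Fej\'er kernel turns this into almost equal gaps, and a perturbative analysis gives exact equality. We take this scheme from them. Instead of the minimum we work with a quadratic quantity, for which the auxiliary polynomials of Cohn and Kumar \cite{CK} are available. Counting zeros to show that optimal weights are positive is a standard idea from the theory of best quadrature formulas \cite{Zh}.

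\section{Notation and remarks}
\subsection{Basic notation}
On $\T$, Fourier coefficients, convolutions, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ carry the factor $1/2\pi$, while integrals that are written out do not. The constants $c,C$ and those in $\lesssim$, $\asymp$, $O(\cdot)$ are absolute. The number $N$ is always large, and $o(\cdot)$ refers to $N\to\infty$, uniformly in $\alpha$ and $P$.

We scale so that $|P|=\pi$. Let $B_r$ be the disc of radius $r$ about $0$, let $B=B_1$, and let $R_N$ be a regular $N$-gon of area $\pi$ centered at $0$. Put
$$\alpha=\frac1{2\e^2},\qquad \be=\min(\e,1),\qquad n_\e=\min(N,1/\be),\qquad \delta=\frac{n_\e^2}{N^4}\le\frac1{N^2}.$$
Since the area is fixed, we may use the kernel
$$K(x)=\e^{-3}e^{-|x|^2/2\e^2}\quad(\e\le1),\qquad K(x)=\e^2\big(e^{-|x|^2/2\e^2}-1\big)\quad(\e>1).$$
For a bounded set $E$ let $V_E=K*\one_E$, and let $v_0$ be the value of $V_B$ on $\partial B$. Our task is to minimize the deficit
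$$D(E)=\int_BV_B-\int_EV_E+2v_0(|E|-\pi).$$
For two sets $E,E'$ and $g=\one_{E'}-\one_E$,
\begin{equation}\label{expand}
D(E)-D(E')=2\int g\,(V_E-v_0)+\int g\,(K*g).
\end{equation}
For $\e\le1$ we also use $\Per_\e(E)=\int_E\int_{E^c}K(x-x')=\int K(z)\,|E\setminus(E+z)|\,dz$. Then $D(E)=\Per_\e(E)-\Per_\e(B)-c_\e(|E|-\pi)$ with $c_\e=\int K-2v_0=O(1)$.

\subsection{Polar coordinates}
Let $U(r)$ be twice the value of $V_{B_r}$ on $\partial B_r$. Ordering pairs of points by their modulus gives
\begin{equation}\label{calib}
\begin{gathered}
D(E)=X(E)-\int(\one_E-\one_B)\big(U(|x|)-U(1)\big)dx,\\
X(E)=2\iint_{x\in E,\ x'\notin E,\ |x|>|x'|}K(x-x')\,dx\,dx'.
\end{gathered}
\end{equation}
This is a calibration by concentric circles, as in \cite{Cab}. We write $x=re^{i\theta}$ and use the radial variables $u=1/r$ and $y=1-u$, so that $dx=r^3dy\,d\theta$. Put
$$\kappa(\phi;y,y')=(rr')^3K(re^{i\phi}-r'),\quad \kappa(\phi)=\kappa(\phi;0,0),\quad\kappa^+(\phi)=\be^{-3}e^{-c\phi^2/\be^2}.$$
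For $|\phi|\le\pi$ and $|y|,|y'|\le1/4$, the identity $|re^{i\phi}-r'|^2=(r-r')^2+2rr'(1-\cos\phi)$ gives
\begin{equation}\label{kernel}
|\kappa(\phi;y,y')-\kappa(\phi)|\lesssim\big(|y|+|y'|+(y-y')^2/\be^2\big)\,\kappa^+(\phi).
\end{equation}
For an even function $j$ on $\T$ let $j_k=\int j(\phi)\cos k\phi\,d\phi$. By the divergence theorem, $U'(r)=2r\int K(re^{i\phi}-r)(1-\cos\phi)\,d\phi$. Hence $U'(1)=2(\kappa_0-\kappa_1)$, and $U',U'',U'''$ are $O(1)$ on $[1/2,2]$.

If $E=\{y<h(\theta)\}$, then \eqref{calib} becomes a formula of Fuglede type (compare \cite{F2M3}):
\begin{equation}\label{graph}
\begin{aligned}
D(E)={}&\frac12\iint\int_{h(\theta')}^{h(\theta)}\!\int_{h(\theta')}^{h(\theta)}\kappa(\theta-\theta';y,y')\,dy\,dy'\,d\theta\,d\theta'\\
&-\int\!\int_0^{h(\theta)}(U(r)-U(1))\,r^3\,dy\,d\theta.
\end{aligned}
\end{equation}
Its quadratic part is $Q(h)=\sum_k\lambda_k|\wh h(k)|^2$, where $\lambda_k=2\pi(\kappa_1-\kappa_k)$. We write $Q_+$ for the sum over $|k|\ge2$. If $\|h\|_\infty\le1/4$, then \eqref{kernel} yields
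\begin{equation}\label{fuglede}
|D(E)-Q(h)|\lesssim\big(\|h\|_\infty+\|h'\|_\infty^2\big)\sum_k\min(1+k^2,\be^{-2})\,|\wh h(k)|^2.
\end{equation}

For small $\e$ we have $|\kappa(\phi)-\e^{-3}e^{-\phi^2/2\e^2}|\lesssim\e^2\kappa^+(\phi)$, and so
\begin{equation}\label{beta}
2\pi(\kappa_0-\kappa_k)=(1+O(\e^2))\beta_k,\qquad\beta_k=(2\pi)^{3/2}\e^{-2}\big(1-e^{-\e^2k^2/2}\big).
\end{equation}

\subsection{Theta functions}
For $k\ge1$, the number $\kappa_k$ is a fixed positive multiple of the Bessel function $I_k(\e^{-2})$. Hartman and Watson \cite{HW} proved that for every $t>0$ there is a finite positive measure $\eta$ with $I_k(t)=\int_0^\infty e^{-sk^2}d\eta(s)$ for all $k\ge0$. Hence $\lambda_k=\int(1-e^{-s(k^2-1)})\,d\tilde\eta(s)$ for $k\geq1$, with $\tilde\eta\ge0$. In particular, $\lambda_k$ increases and $\lambda_k/(k^2-1)$ decreases for $k\ge2$. We have
\begin{equation}\label{sizes}
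|\lambda_0|\lesssim1,\qquad\lambda_1=0,\qquad\lambda_k\asymp\min(k^2,\be^{-2})\quad(k\ge2),\qquad\kappa_1\asymp\be^{-2}.
\end{equation}
For small $\e$ this follows from \eqref{beta}. Otherwise use $\lambda_2\le\lambda_k\le2\pi\kappa_1$, where both bounds are continuous and positive in $\e$ and tend to $2\pi^2$ as $\e\to\infty$.

For $|k|\ge2$ we can now write
\begin{equation}\label{mixture}
m_k:=\frac{\lambda_k}{(k^2-1)^2}=\int_0^\infty\rho(\sigma)e^{\sigma}e^{-\sigma k^2}d\sigma,\qquad\rho(\sigma)=\int\min(\sigma,s)\,d\tilde\eta(s).
\end{equation}
The function $\rho$ is increasing and concave. Since $1-e^{-t}\asymp\min(1,t)$, \eqref{sizes} gives $\rho(\sigma)\asymp\min(1,\sigma/\be^2)$ for $\sigma\le1$.

A line that misses the origin is the graph of a \emph{sinusoid} $u=a\cos\theta+b\sin\theta$. So if $P=\{y<h(\theta)\}$ is a convex polygon whose vertices have arguments $x_j$, then $u=1-h$ satisfies
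\begin{equation}\label{mu}
u''+u=\wh u(0)\,\mu,\qquad\mu=2\pi\sum_jw_j\delta_{x_j},\qquad w_j>0,\quad\sum_jw_j=1.
\end{equation}
Thus $\wh\mu(\pm1)=0$ and $Q_+(h)=\wh u(0)^2\sum_{|k|\ge2}m_k|\wh\mu(k)|^2$. Put $q_n=\sum_{k\ne0}m_{nk}$. From \eqref{fuglede}, \eqref{sizes} and the monotonicity of $\lambda_k/(k^2-1)$ we get
\begin{equation}\label{regular}
D(R_N)=(1+O(N^{-2}))\,q_N,\qquad q_{N-1}\asymp q_N\asymp\delta,\qquad q_{N-1}\ge(1+2/N)\,q_N.
\end{equation}

\subsection{Quoted results}
Besides \cite{HW} and the Riesz rearrangement inequality, we use four known results.
\begin{enumerate}[(A)]
\item (\cite{CK}, proof of Theorem 1.2 for the regular $n$-gon.) Let $\Phi(x)=F(\cos x)$, where $F$ and all its derivatives are nonnegative on $[-1,1]$. There is an even trigonometric polynomial $H\le\Phi$ of degree less than $n$ with $\wh H\ge0$ and $H(2\pi j/n)=\Phi(2\pi j/n)$ for $0<j<n$.
\item (Sturm's theorem, see \cite{MSW,Ang}.) If a nonzero real measure $\nu$ on $\T$ has at most $2n$ cyclic sign changes, then $\vartheta_\sigma*\nu$ has at most $2n$ zeros, counted with multiplicity.
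\item (\cite{FMP}.) If $|E|=\pi$, then the perimeter of $E$ is at least $2\pi+c\,A(E)^2$, where $A(E)=\min_z|E\triangle(B+z)|$.
\item (\cite{Christ}, see also \cite{FL}.) If $|E|=\pi$ and $1/2\le t\le1$, then the measure of $\{(x,x')\in E^2:|x-x'|<t\}$ is at most its value for $B$ minus $c\,A(E)^2$.
\end{enumerate}

\section{Proof of Proposition \ref{model}}\label{sec:model}
\subsection{Nonnegative weights}\label{sec:pos}
Let $\mu=2\pi\sum_{j=1}^nw_j\delta_{x_j}$ with $w_j\ge0$ and $\sum w_j=1$. For an even kernel $\Phi$ put $\mathcal E(\Phi)=\sum_{k\ne0}\wh\Phi(k)|\wh\mu(k)|^2-\sum_{k\ne0}\wh\Phi(nk)$. Suppose that $\Phi=H+R$, where $H$ has degree less than $n$ and $R(2\pi j/n)=0$ for $0<j<n$. Evaluating $\sum_{i,j}w_iw_j\Phi(x_i-x_j)$ for $\mu$ and for equispaced points gives
\begin{equation}\label{lp}
\mathcal E(\Phi)=\sum_{k\ne0}\wh H(k)|\wh\mu(k)|^2+R(0)\sum_j\Big(w_j-\frac1n\Big)^2+\sum_{i\ne j}w_iw_jR(x_i-x_j).
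\end{equation}
By the Jacobi triple product, $\vartheta_\sigma$ is a product of positive increasing affine functions of $\cos x$. So (A) applies and $\mathcal E(\vartheta_\sigma)\ge0$. This is the proposition for $\mu\ge0$.

The first refinement is a stability estimate in terms of the Fej\'er kernel
$$F_N(x)=\sum_{|k|<N}\Big(1-\frac{|k|}N\Big)e^{ikx}=\frac1N\,\frac{\sin^2(Nx/2)}{\sin^2(x/2)}.$$

\begin{lemma}\label{stable}
Let $\mu\ge0$ be as above with $n=N$ and $\wh\mu(1)=0$. Then, with distances taken on $\T$,
\begin{align*}
\sum_{|k|\ge2}m_k|\wh\mu(k)|^2-q_N\gtrsim{}&\sum_{2\le|k|\le N/2}m_k|\wh\mu(k)|^2+\delta N\sum_j\Big(w_j-\frac1N\Big)^2\\
&+\delta\sum_{i\ne j}\frac{w_iw_jF_N(x_i-x_j)}{1+N^2|x_i-x_j|^2}.
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{mixture}, the left side is at least $\int\rho(\sigma)\mathcal E(\vartheta_\sigma)\,d\sigma$. The Poisson kernel satisfies
$$\Pi_t(x)=\sum_ke^{-t|k|}e^{ikx}=\int_0^\infty\frac{t\,e^{-t^2/4\sigma}}{2\sqrt\pi\,\sigma^{3/2}}\,\vartheta_\sigma(x)\,d\sigma,$$
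and $\rho(t^2)\le(1+t^2/\sigma)\rho(\sigma)$ by concavity. So the left side is $\gtrsim\int_0^\infty t\rho(t^2)\mathcal E(\Pi_t)\,dt$.

We apply \eqref{lp} to $\Pi_t$ with $R=\Pi_tF_N/Z_t\geq0$, where $Z_t=\sum_j\wh F_N(j)e^{tj}$. For $k\ge0$,
$$\wh H(k)=\frac1{Z_t}\sum_{j>k}\wh F_N(j)\big(e^{t(j-k)}-e^{-t(j-k)}\big)\ge0,$$
and this vanishes for $k\ge N-1$. If $t\ge1/N$ and $k\le N/2$, the terms with $j\ge3N/4$ give $\wh H(k)\gtrsim e^{-tk}$. The range $1/k\le t\le2/k$ then produces the first term of the lemma, because $k^{-2}\rho(k^{-2})\asymp m_k$. For $1/N\le t\le2/N$ we have $Z_t\asymp N$ and $R(x)\asymp F_N(x)/(1+N^2x^2)$. This range produces the other two terms.
\end{proof}

\subsection{Signed weights}
The second refinement says that the inequality can be detected by a bounded test function. For $T\ge1$ let
$$\Psi(s)=\max_{|g|\le T}(2gs-g^2).$$
This is a convex $C^1$ function with $\Psi(s)\le s^2$, and equality holds for $|s|\le T$. The next lemma therefore implies Proposition \ref{model}.

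\begin{lemma}\label{signed}
Let $\mu$ be as in Proposition \ref{model}, and let $T=C_0(1+1/(n\sqrt\sigma))$ with a sufficiently large absolute constant $C_0$. Then
$$\big\langle\Psi(\vartheta_{\sigma/2}*\mu-1),1\big\rangle\ge\sum_{k\ne0}e^{-\sigma n^2k^2}.$$
\end{lemma}
\begin{proof}
Add $\eta\,\wh{\mu_-}(0)$ to the left side, where $\eta>0$ and $\mu_-$ is the negative part. It suffices to prove the bound for every such $\eta$. By weak compactness there is now a minimizer $\mu$. Put $v=\vartheta_{\sigma/2}*\mu$ and $W=\vartheta_{\sigma/2}*\Psi'(v-1)$. The function $v$ has mean $1$ and is not constant.

Varying masses and positions gives a number $\lambda$ such that $W=\lambda$ and $W'=0$ at the $n_+\le n$ positive atoms, while $W=\lambda+\eta$ holds $\mu_-$-almost everywhere. Consequently
$$\lambda\ge\langle W,\mu\rangle=\langle\Psi'(v-1),v\rangle>\langle\Psi'(v-1),1\rangle=\langle W,1\rangle.$$
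Since $(\Psi'(v-1)+2)v\ge0$, with strict inequality somewhere, we also get $\lambda>-2$. Moreover $\lambda\le\max W<2T$. Hence $\Psi'(v-1)-\lambda$ has the same sign as $v-(1+\lambda/2)$, and $\mu-(1+\lambda/2)\,d\theta$ has at most $2n_+$ sign changes. Applying (B) twice, we see that $W-\lambda$ has at most $2n_+$ zeros. The double zeros at the atoms account for all of them. So $W-\lambda$ does not change sign, and $W\le\lambda$ because of its mean. This forces $\mu_-=0$.

Now $v\ge0$, and comparison with equispaced points gives
$$\lambda=\langle\Psi'(v-1),v\rangle\lesssim1+\langle\Psi(v-1),1\rangle\lesssim1+1/(n\sqrt\sigma).$$
Suppose that $\max v>T$. Then some arc of length $\ell=\min(1,\sqrt\sigma)$ has mass $\gtrsim T\ell$, so $v\gtrsim T$ on that arc. Since $\Psi'(v-1)\ge-2$ everywhere, $\lambda=W(x)\ge cT-C$ at an atom $x$ in the arc. This is impossible for large $C_0$. Hence $\Psi(v-1)=(v-1)^2$, and \S\ref{sec:pos} applies.
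\end{proof}

\section{Proof of the Main Result}\label{sec:main}
Let $P$ be a simple polygon of area $\pi$ with at most $N$ sides. By \eqref{regular} we may assume that $D(P)\le2q_N\lesssim\delta$. The proof has two parts. The first shows that
\begin{equation}\label{gap}
D(P)\ge D(R_N)+c\,\delta/N\qquad\text{if $P$ is not convex.}
\end{equation}
\begin{enumerate}
\item In \S\ref{sec:annulus} and \S\ref{sec:disc} we show that $P$ is close to a disc, and that its parts far from the circle can be cut off at a profit.
\item In \S\ref{sec:wasted} we find a vertex of negative mass. Lemma \ref{signed} then applies with $n=N-1$ and provides a test function (\S\ref{sec:test}).
\item In \S\ref{sec:wide} and \S\ref{sec:narrow} we use this function to prove $D(P)\ge q_{N-1}-o(\delta/N)$, and hence \eqref{gap}.
\end{enumerate}
The second part treats convex polygons.
\begin{enumerate}\setcounter{enumi}{3}
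\item In \S\ref{sec:gaps}, Lemma \ref{stable} shows that the vertices are almost equispaced.
\item In \S\ref{sec:distance} and \S\ref{sec:final} we show that the error of the quadratic approximation changes by less than the quadratic form itself.
\end{enumerate}

\section*{Part 1 of the proof}
\subsection{Sets in a thin annulus}\label{sec:annulus}
Let $\omega\le1/10$. An \emph{$\omega$-truncation} of $P$ is a set $E=(P\cup B_{1-\omega_1})\cap B_{1+\omega_2}$ with $\omega/2\le\omega_1,\omega_2\le\omega$. We always write $a=|E\triangle P|$ and $\gamma(a)=\min(\sqrt a,a/\e)$. The next lemma is a standard truncation argument (compare \cite{F2M3}).

\begin{lemma}\label{trunc}
Let $c_0$ be a small absolute constant. Suppose that $\e\le c_0\omega$ and that the part of $P\triangle B$ where $||x|-1|\ge\omega/2$ has area at most $c_0\omega^2$. Then some $\omega$-truncation satisfies $D(P)\ge D(E)+c\gamma(a)$.
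\end{lemma}
\begin{proof}
Let $A_r=P\setminus B_r$ and $a(r)=|A_r|$. Then
$$\Per_\e(P)-\Per_\e(P\cap B_r)=\Per_\e(A_r)-2J(r),\qquad J(r)=\int_{A_r}\int_{P\cap B_r}K(x-x').$$
Rearrangement gives $\Per_\e(A_r)\gtrsim\gamma(a(r))$. Fix a large constant $\Lambda$, and put $r_0=1+\omega/2$ and $r_{i+1}=r_i+\Lambda\sqrt{a(r_i)}$. Stop at the first $i$ for which $a(r_i)\le\e^2/\Lambda$ or $a(r_{i+1})\ge a(r_i)/2$.

In the first case take $r=r_i+\Lambda\e$. Then $V_P\le\frac14\int K$ on $A_r$, so the difference above is at least $\int_{A_r}(\int K-2V_P)\gtrsim a(r)/\e$. Otherwise $\Per_\e(A_r)\gtrsim\sqrt{a(r_i)/\Lambda}$ on $[r_i,r_{i+1}]$. Since $\int|z|K\lesssim1$, the mean of $J$ over that interval is $\lesssim\sqrt{a(r_i)}/\Lambda$. In both cases some $r$ gains $c\gamma(a(r))$. The areas halve until we stop, so $r\le1+\omega$ for small $c_0$.

The same argument for the complement fills an inner disc. The area term in $D$ changes by $O(a)$, which is absorbed when $c_0$ is small.
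\end{proof}

We regard any set $E$ with $B_{1-\omega}\subset E\subset B_{1+\omega}$ as a subset of the cylinder $\{(\theta,y)\}=\T\times\R$. Throughout Part 1 we put
$$f=\one_E-\one_{y<0},\qquad h(\theta)=\int f\,dy,\qquad M_0=\iint yf\,dy\,d\theta.$$
Then $f=0$ for $|y|\ge2\omega$, and $M_0\ge\pi\|h\|_2^2$ and $M_0\gtrsim(\iint|f|)^2$. By \eqref{calib},
\begin{equation}\label{DX}
D(E)=X(E)-\big(2(\kappa_0-\kappa_1)+O(\omega)\big)M_0.
\end{equation}
Let $X_j$ denote $X(E)$ with $\kappa(\phi;y,y')$ replaced by an even function $j(\phi)$. Inserting $\one_E=\one_{y<0}+f$ and symmetrizing in $\theta,\theta'$ gives the identity
\begin{equation}\label{Xj}
X_j=2j_0M_0-2\pi\sum_kj_k|\wh h(k)|^2.
\end{equation}

\begin{lemma}\label{coercive}
There is an absolute $\omega_0>0$ such that, for $\e\le\omega\le\omega_0$ and some $s\asymp\omega$,
\begin{gather}
M_0\le\pi\sum_ke^{-s^2k^2/2}|\wh h(k)|^2+C\omega^2X(E),\label{poincare}\\
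X(E)+M_0\le CD(E)+C'\big(|\wh h(0)|^2+|\wh h(1)|^2\big).\label{coer}
\end{gather}
\end{lemma}
\begin{proof}
For $z\in\R^2$ let $d(z)$ be the measure of the set of points $p$ of the cylinder with $p\notin E$ and $p+z\in E$. Put
$$X^\flat_s=2\int_{z_2>0}s^{-3}e^{-|z|^2/2s^2}d(z)\,dz.$$
Comparing kernels gives $X(E)\ge(1-C\omega)X^\flat_{\e'}$ with $\e'=(1-C\omega)\e$. Here we use that the periodization of $e^{-\phi^2/2\e^2}$ is at most $(1+C\e)e^{-(1-\cos\phi)/\e^2}$. For positive integers $l$ we have $d(lz)\le l\,d(z)$, and hence $X^\flat_{l\e'}\le X^\flat_{\e'}$.

Choose $s=l\e'\in[100\omega,101\omega]$ and let $j$ be the periodization of $s^{-3}e^{-\phi^2/2s^2}$. Since $d(z)=0$ for $z_2>4\omega$, we obtain $X(E)\ge0.9X_j$. Now $j_k=\sqrt{2\pi}\,s^{-2}e^{-s^2k^2/2}$, so \eqref{Xj} gives \eqref{poincare}. It also gives
$$X_j\ge2(j_0-j_2)M_0-C\big(|\wh h(0)|^2+|\wh h(1)|^2\big).$$
By \eqref{beta}, $j_0-j_2=(4+O(\omega^2))(\kappa_0-\kappa_1)$. Thus \eqref{coer} follows from \eqref{DX}.
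\end{proof}

\subsection{The polygon is close to a disc}\label{sec:disc}
Translate $P$ so as to minimize
$$M(P)=\int_{P\triangle B}\big|\min(|x|^2,4)-1\big|\,dx=\text{const}-\int_P(4-|x|^2)_+\,dx.$$
Then $\int_{P\cap B_2}x\,dx=0$. Together with $|P|=\pi$, this shows that every $\omega$-truncation satisfies
\begin{equation}\label{low}
|\wh h(0)|+|\wh h(1)|\lesssim M_0+a,\qquad M_0+\omega a\lesssim M(P).
\end{equation}
Note also that $|P\triangle B|^2\lesssim M(P)\lesssim A(P)$.

\begin{lemma}\label{close}
For every $\e>0$ we have $M(P)\lesssim\delta$.
\end{lemma}
\begin{proof}
First let $\e\le\e_0$, where $\e_0$ is a small absolute constant. Put $c_*=\frac12\int|z_1|K$, which does not depend on $\e$. Since $|B\setminus(B+z)|\le2|z|$, we have $\Per_\e(P)\le2\pi c_*+C\delta$. By subadditivity in $z$, it follows that $|P\triangle(P+z)|\lesssim\e+|z|$. Let $v$ be a mollification of $\one_P$ at scale $\sqrt\e$. Then $\|v-\one_P\|_{L^1}\lesssim\sqrt\e$ and $\|\nabla^2v\|_{L^1}\lesssim1/\sqrt\e$. Taylor's formula and Jensen's inequality give
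$$c_*\int|\nabla v|\le\frac12\int K(z)\|v(\cdot+z)-v\|_{L^1}dz+C\sqrt\e\le\Per_\e(P)+C\sqrt\e.$$
By the coarea formula, some set $\{v>t\}$ with $\e^{1/4}<t<1-\e^{1/4}$ has perimeter at most $2\pi+C(\e^{1/4}+\delta)$. It differs from $P$ by a set of area $O(\e^{1/4})$. By (C), $M(P)$ is as small as we like if $\e_0$ is small and $N$ is large. Lemmas \ref{trunc} and \ref{coercive} with $\omega=\omega_0$, together with \eqref{low}, now give $M_0+\gamma(a)\lesssim\delta+(M_0+a)^2$. Hence $M(P)\lesssim M_0+a\lesssim\delta$.

Now let $\e>\e_0$. Up to a constant, $K$ is a positive mixture of the kernels $\one_{B_t}$, with density $\gtrsim1$ for $1/2\le t\le1$. By the Riesz inequality and (D), some translate of $P$ satisfies $|P\triangle B|\lesssim\sqrt\delta$. Put $\zeta(x)=1+\min(|x|,\e)^2$. The radial derivative of $V_B$ is $-\int K(r-e^{i\phi})\cos\phi\,d\phi$, which is negative and is $\asymp-r$ for $r\le2\max(1,\e)$. Hence
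\begin{equation}\label{zeta}
|V_B(x)-v_0|\gtrsim\min(||x|-1|,1)\,\zeta(x),\qquad|K(x-x')|\lesssim\zeta(x)+\zeta(x').
\end{equation}
Let $I=\int_{P\triangle B}|V_B-v_0|$. By \eqref{expand} for the pair $B,P$, we have $2I\le D(P)+C\sqrt\delta(\sqrt\delta+I)$. So $M(P)\lesssim I\lesssim\delta$.
\end{proof}

The last computation applies to every translate with $|P\triangle B|\lesssim\sqrt\delta$. It also shows that
\begin{equation}\label{zetaint}
\int_{P\triangle B}\zeta\lesssim N^{-2}\qquad(\e>\e_0).
\end{equation}

\subsection{A vertex of negative mass}\label{sec:wasted}
For the rest of Part 1, $P$ is not convex. We translate it by at most $N^{-10}$ so that no line through two vertices contains $0$. This adds a harmless $O(N^{-10})$ to \eqref{low}. Let $u_*(\theta)$ be the measure of $\{u\in(0,2):e^{i\theta}/u\notin P\}$.

\begin{lemma}\label{wasted}
There is a function $\tilde u$ with $\int|\tilde u-u_*|\lesssim|B_{1/2}\setminus P|$ such that $\tilde u''+\tilde u$ is the sum of a nonpositive point mass and a combination of $\delta_x$ and $\delta'_x$ at no more than $N-1$ points $x$.
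\end{lemma}
\begin{proof}
The rays through the vertices cut the plane into sectors. Their openings are less than $\pi$, because $P$ is close to $B$. In each sector the sides of $P$ are disjoint graphs of positive sinusoids. So the components of the complement of $P$ in a sector, which we call \emph{gaps}, are convex. The thickness of a gap in the variable $u$ is a sinusoid, unless the gap reaches the origin.

We discard the gaps that meet $B_{1/4}$, and define $\tilde u$ on the sector as the total thickness of the others. Each gap $G$ causes an $L^1$ error $\lesssim|G\cap B_{1/2}|$. For a retained gap this holds because $du\,d\theta=|x|^{-3}dx\le64\,dx$ on $G$. For a discarded gap, contraction toward a point of $G\cap B_{1/4}$ gives $|G\cap B_r|\lesssim r^2|G\cap B_{1/2}|$ for $r\ge1/2$, and this bounds $\int_{G\setminus B_{1/2}}|x|^{-3}$. It remains to modify $\tilde u$ so that at one vertex it is continuous and its derivative does not jump upward.

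Call a vertex a \emph{fold} if both its sides lie on the same side of the line through it and $0$. Traverse $\partial P$ counterclockwise and follow the angle from the position vector to the direction of travel. This angle crosses $\pi\Z$ only at folds, upward at convex folds and downward at reflex folds. Its total increment is $0$ or $2\pi$. So if there is a reflex fold, there is also a convex fold. Therefore $P$ has a vertex that is either reflex and not a fold, or a convex fold.

Let this vertex have argument $0$, let $\ell$ be the smaller opening of the two adjacent sectors, and put $J=(-\ell/100,\ell/100)$. We repeat the construction in the sector over $J$. If the vertex is reflex and not a fold, all gaps are still convex, and the thickness of the gap at the vertex has a concave corner.

If it is a convex fold, one gap consists of a region $\{u_1<u<u_2\}$ minus a wedge lying over one half of $J$. Its thickness again has a concave corner. The functions $u_1,u_2$ are nonnegative sinusoids on $(-\ell,\ell)$, or $u_2=\infty$, so on $J$ they differ from their values at $0$ by at most two percent. There are three cases.
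\begin{itemize}
\item If $u_2(0)\le6$, we retain this gap, with the same type of error as before.
\item If $u_2(0)>6$ and $u_1(0)>3$, we discard it without error.
\item If $u_2(0)>6$ and $u_1(0)\le3$, it contains $\{3.1<u<5.8\}$ over half of $J$. We discard it, with error at most $2|J|\lesssim|B_{1/2}\setminus P|$.
\end{itemize}

We obtain a continuous function on $J$ with $L^1$ error $\lesssim|B_{1/2}\setminus P|$ whose derivative does not jump upward at $0$. It equals a sinusoid $u_+$ toward the wider sector and a sinusoid $u_-$ toward the narrower one. Let $\tilde u_\pm$ be the sinusoids that define $\tilde u$ on these two sectors. The $L^1$ norm of a sinusoid on $(-\ell,\ell)$ is comparable to its norm on half of $J$. So $u_\pm-\tilde u_\pm$ have norm $\lesssim|B_{1/2}\setminus P|$ on $(-\ell,\ell)$. Replacing $\tilde u$ by $\tilde u_++u_--u_+$ on the narrower sector finishes the proof.
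\end{proof}

\subsection{A test function}\label{sec:test}
We call the Gaussian \emph{wide} if $\e\ge N^{-0.55}$ and \emph{narrow} if $N^{-2.5}\le\e<N^{-0.55}$. Smaller $\e$ are treated at the end of \S\ref{sec:narrow}. Put $\lambda_k^*=\lambda_k$ in the wide case and $\lambda_k^*=\beta_k$ in the narrow case, and let
$$L=\log^2N,\qquad S=\sqrt\delta\,\log^3N.$$

\begin{lemma}\label{test}
Let $E$ be an $\omega$-truncation of $P$ with $a=o(1/N)$. There is a function $W\in C^2(\T)$ of mean zero such that $\psi=-W''-W$ satisfies
\begin{gather*}
\be\|\psi\|_\infty+\|W'\|_\infty\lesssim S,\qquad\|W\|_\infty\lesssim S^2,\\
2\langle\psi,h\rangle-\sum_{|k|\ge2}\frac{|\wh\psi(k)|^2}{\lambda^*_k}\ge q_{N-1}-\frac{CSa}{\be}-o(\delta/N).
\end{gather*}
\end{lemma}
\begin{proof}
Lemma \ref{wasted} gives $\int|\tilde u-(1-h)|\lesssim a$. By \eqref{low}, the mean $m$ of $\nu=\tilde u''+\tilde u$ is $1+o(1/N)$. Any combination of $\delta_x$ and $\delta_x'$ is a limit of measures with at most one positive atom. So Lemma \ref{signed} holds for $\nu/m$ with $n=N-1$.

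Truncate $\vartheta_{\sigma/2}*\nu-m$ at height $\pm mT$ and subtract the mean. This gives functions $g_\sigma$ of mean zero with $\|g_\sigma\|_\infty\lesssim1+1/(N\sqrt\sigma)$ and
\begin{equation}\label{dual}
2\langle g_\sigma,\vartheta_{\sigma/2}*\nu\rangle-\|g_\sigma\|_2^2\ge m^2\sum_{k\ne0}e^{-\sigma n^2k^2}.
\end{equation}
Let $\rho_*(\sigma)=\rho(\sigma)e^\sigma$ in the wide case and $\rho_*(\sigma)=(2\pi)^{3/2}\min(\sigma/\e^2,1/2)$ in the narrow case. Then $m_k^*=\int_0^\infty\rho_*e^{-\sigma k^2}d\sigma$ equals $m_k$ or $\beta_k/k^4$, respectively. In both cases $(k^2-1)^2m_k^*\le\lambda_k^*$, and \eqref{beta} gives $\sum_{k\ne0}m^*_{nk}=q_{N-1}+o(\delta/N)$. Define
$$W=\int_0^{L/N^2}\rho_*(\sigma)\,\vartheta_{\sigma/2}*g_\sigma\,d\sigma.$$
For $i=0,1,2$ we have
$$\|W^{(i)}\|_\infty\lesssim\frac{\sqrt L}N\int_0^{L/N^2}\min(1,\sigma/\be^2)\,\sigma^{-(i+1)/2}\,d\sigma,$$
which gives the stated bounds. By Cauchy--Schwarz, $\sum|\wh\psi(k)|^2/\lambda_k^*\le\int_0^{L/N^2}\rho_*\|g_\sigma\|_2^2\,d\sigma$. Also $\langle W,\nu\rangle=\langle\psi,1-\tilde u\rangle=\langle\psi,h\rangle+O(Sa/\be)$. Now integrate \eqref{dual} against $\rho_*$ over $(0,L/N^2)$. The omitted range $\sigma>L/N^2$ contributes only $O(N^{-10})$ to $\sum_{k\neq0} m^*_{nk}$.
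\end{proof}

\subsection{Wide Gaussians}\label{sec:wide}
Here $\delta=N^{-4}\be^{-2}$. Let $\omega=N^{-1.1}$ and $E=(P\cup B_{1-\omega})\cap B_{1+\omega}$. Then $a\lesssim\delta/\omega=o(1/N)$. We claim that
\begin{equation}\label{profit}
D(P)\ge D(E)+c\,a\,\omega/\be^2.
\end{equation}
Suppose that $\e\le\e_0$. Splitting $P\triangle B$ at distance $\sqrt{\delta/\e}$ from the unit circle, we get from Lemma \ref{close} that
$$\|V_P-V_B\|_\infty\lesssim\e^{-3}\sqrt{\e\delta}=o(\omega/\e^2).$$
On the other hand, $|V_B-v_0|\gtrsim\omega/\e^2$ on $E\triangle P$, and there $V_B-v_0$ has the sign of $\one_E-\one_P$. Since $K$ is positive definite, \eqref{expand} gives \eqref{profit}. If $\e>\e_0$, then \eqref{zeta} and \eqref{zetaint} give $|V_P-V_B|\lesssim N^{-2}\zeta$, while $|V_B-v_0|\gtrsim\omega\zeta$ on $E\triangle P$. The last term of \eqref{expand} is $O(N^{-2}\int_{E\triangle P}\zeta)$. So \eqref{profit} holds in this case too.

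By \eqref{kernel}, $X(E)=X_\kappa+O(N^{-1.1})X_{\kappa^+}$. Put $Y=2M_0-2\pi\|h\|_2^2\ge0$. Then \eqref{DX}, \eqref{Xj} and \eqref{sizes} give
$$D(E)=(1+O(N^{-1.1}))\big(\kappa_1Y+Q_+(h)\big)+O\big(|\wh h(0)|^2+|\wh h(1)|^2\big).$$
The last term is $O(\delta^2+a^2)$ by \eqref{low}. Completing the square shows that $Q_+(h)\ge2\langle\psi,h\rangle-\sum|\wh\psi(k)|^2/\lambda_k$. Both $a^2$ and $Sa/\be$ are $o(a\omega/\be^2)$. Thus Lemma \ref{test} and \eqref{profit} give $D(P)\ge q_{N-1}-o(\delta/N)$.

\subsection{Narrow Gaussians}\label{sec:narrow}
Let $\omega=N^{-0.52}$. Since $\delta/\omega=o(\omega^2)$, Lemma \ref{trunc} provides a truncation $E$. By \eqref{coer} and \eqref{low}, $X(E)+M_0+\gamma(a)\lesssim\delta$. In particular,
\begin{equation}\label{profit2}
D(P)\ge D(E)+\frac{c\,a}{\e+\delta},\qquad\text{and}\qquad\frac S\e=o\Big(\frac1{\e+\delta}\Big).
\end{equation}
With $s$ from Lemma \ref{coercive}, put
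$$h_*(\theta)=\sum_{|k|\ge2}e^{-s^2k^2/2}\,\wh h(k)e^{ik\theta},\qquad Z=\langle h_*,h\rangle\ge\|h_*\|_2^2.$$
Then \eqref{poincare} says that $M_0\le\pi Z+o(\delta/N)$. By \eqref{DX} and \eqref{beta},
\begin{equation}\label{DZ}
D(E)\ge X(E)-(1+o(1))\beta_1Z-o(\delta/N).
\end{equation}

The annulus is now wider than the Gaussian, so we cannot expand $X(E)$. Instead we bound it below by a linear functional of $h$. With $\psi_1=\psi+\beta_1h_*$, we claim that
\begin{equation}\label{linear}
X(E)\ge2\langle\psi_1,h\rangle-\sum_{|k|\ge2}\frac{|\wh\psi_1(k)|^2}{\beta_k}-CLS^2\big(\sqrt{M_0}+\e S+S^2\big).
\end{equation}

Define $g$ of mean zero by $\wh g(k)=\wh\psi_1(k)/\beta_k$. Since $\|h_*\|_\infty\lesssim\sqrt{\delta/s}$, both $\e\psi_1$ and the mean-zero primitive of $\psi_1$ are $O(S)$. We have
$$\frac{(2\pi)^{3/2}}{\beta_k}=\e^2+\frac{\chi(\e k)}{k^2},\qquad\chi(t)=\frac{t^2}{e^{t^2/2}-1}.$$
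As $\chi$ is a Schwartz function, the multiplier $\chi(\e k)$ is uniformly bounded on $L^\infty$. Therefore $|g(\theta)-g(\theta')|\lesssim S(\e+|\theta-\theta'|)$.

Let $G(\phi)=\e^{-3}e^{-\phi^2/2\e^2}$. Fix $\theta,\theta'$ such that $\phi=\theta-\theta'$ satisfies $|\phi|\le\e\sqrt L$ and $b=g(\theta)-g(\theta')>0$. For $|y|,|y'|\le2\omega$ and $0<y-y'<2b$,
$$\frac{\kappa(\phi;y,y')}{G(\phi)}\ge\Gamma(y):=1-C\big(L\min(|y|,2\omega)+Lb+b^2/\e^2\big).$$
The function $\Gamma$ is $1-o(1)$ and has Lipschitz constant $O(L)$. Let $p(y,y')=\Gamma(y)$ if $0<y-y'<b/\Gamma(y)$, and $p=0$ otherwise. Then
$$\int p\,dy'=b,\qquad\int p\,dy=b+O(Lb^2),\qquad\iint_{y'<0<y}p=\frac{b^2}2+O\Big(Lb^3+\frac{b^4}{\e^2}\Big).$$
For $y>y'$ we have
$$\one_E(\theta,y)\one_{E^c}(\theta',y')\ge f(\theta,y)-f(\theta',y')-\one_{y'<0<y},$$
and the left side vanishes unless $|y|,|y'|\le2\omega$. Integrating against $p$, we see that the ordered pair $(\theta,\theta')$ contributes to $X(E)$ at least
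$$G(\phi)\Big[2b\big(h(\theta)-h(\theta')\big)-b^2-Cb^2\Big(L\int|f(\theta',y')|\,dy'+Lb+\frac{b^2}{\e^2}\Big)\Big].$$
Now integrate over all such pairs. The first two terms are symmetric in $\theta,\theta'$, and extending them to all $\phi\in\R$ changes their integral by $O(N^{-20})$. By Plancherel they give $\sum\beta_k(2\operatorname{Re}\wh g(k)\overline{\wh h(k)}-|\wh g(k)|^2)$. The bound $b\lesssim S(\e+|\phi|)$ controls the other terms, and \eqref{linear} follows.

The error in \eqref{linear} is $o(Z)+o(\delta/N)$. Moreover,
$$\sum_{|k|\ge2}\frac{|\wh\psi(k)|^2}{\beta_k^2}\lesssim\e^4\|\psi\|_2^2+\|W\|_2^2=o(\delta/N).$$
So the cross terms in $\sum|\wh\psi_1(k)|^2/\beta_k$ are also $o(Z)+o(\delta/N)$. Combining \eqref{DZ}, \eqref{linear} and Lemma \ref{test}, we find
$$D(E)\ge q_{N-1}+\Big(1-\frac{\beta_1}{\beta_2}-o(1)\Big)\beta_1Z-\frac{CSa}\e-o(\delta/N).$$
Since $\beta_1/\beta_2=1/4+o(1)$, \eqref{profit2} gives $D(P)\ge q_{N-1}-o(\delta/N)$. By \eqref{regular}, we have now proved \eqref{gap} for all $\e\ge N^{-2.5}$. (It holds trivially when $D(P)>2q_N$.)

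Finally let $\e<N^{-2.5}$, and choose an integer multiple $\e'\in[N^{-2.5},2N^{-2.5}]$ of $\e$. Subadditivity of $|P\setminus(P+z)|$ and \eqref{gap} for $\e'$ give
$$\Per_\e(P)\ge\Per_{\e'}(P)\ge\Per_{\e'}(R_N)+cN^{-3}.$$
If $|z|\le c/N$, the chords of $R_N$ that are parallel to $z$ and shorter than $|z|$ lie within $O(|z|/N)$ of a supporting line. So $|R_N\setminus(R_N+z)|$ equals $|z|$ times the width of $R_N$ perpendicular to $z$, up to $O(|z|^2/N)$. Hence $\Per_\e(R_N)-\Per_{\e'}(R_N)=O(\e'/N)=o(N^{-3})$. This proves \eqref{gap} for all $\e$.

\section*{Part 2 of the proof}
From now on $P=\{y<h(\theta)\}$ is convex, is centered as in \S\ref{sec:disc}, and satisfies $D(P)\le D(R_N)$. We must show that it is a rotation of $R_N=\{y<h^0(\theta)\}$.

\subsection{The vertices are almost equispaced}\label{sec:gaps}
By Lemma \ref{close} and convexity, $H:=\|h\|_\infty=o(1)$ and $\|h\|_2^2\lesssim\delta$. The barycenter of $P$ is $0$, and $|\wh h(0)|+|\wh h(1)|\lesssim\delta$. From \eqref{mu} we get $h''\le2$. This implies $\|h'\|_\infty^2\lesssim H$, and hence $H^{5/2}\lesssim\|h\|_2^2$. Define the defect
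$$\Delta=Q_+(h)-\wh u(0)^2q_N.$$
By \eqref{fuglede} and \eqref{regular}, $Q_+(h)\lesssim\delta$ and $\Delta\lesssim\delta(H+N^{-2})$. Lemma \ref{stable} bounds the frequencies $2\le|k|\le N/2$ of $h$ by $\Delta$, and $Q_+(h)\lesssim\delta$ bounds the higher ones. So
$$H^{5/2}\lesssim\|h\|_2^2\lesssim\Delta+N^{-4}\lesssim N^{-2}H+N^{-4}.$$
Thus $H\lesssim N^{-4/3}$ and
\begin{equation}\label{small}
\Delta\lesssim\delta N^{-4/3}.
\end{equation}
Write $w_j=(1+a_j)/N$, adding zero weights if $P$ has fewer than $N$ vertices. Lemma \ref{stable} gives $\sum a_j^2\lesssim N\Delta/\delta=o(1)$, so there are exactly $N$ vertices. We order them cyclically and write $x_{j+1}-x_j=2\pi(1+b_j)/N$. The next lemma is our version of the Fej\'er kernel argument in \cite{FS}.

\begin{lemma}\label{gaps}
We have $\sum_jb_j^2\lesssim N\Delta/\delta=o(1)$.
\end{lemma}
\begin{proof}
Put $\xi_j=Nx_j/2\pi$ and $\sinc\xi=\sin(\pi\xi)/(\pi\xi)$. With differences taken modulo $N$, Lemma \ref{stable} gives
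\begin{equation}\label{sinc}
\sum_{i\ne j}\frac{\sinc^2(\xi_i-\xi_j)}{1+|\xi_i-\xi_j|^2}+N\sum_{1\le|k|\le N/2}|\wh\mu(k)|^2\lesssim\frac{N\Delta}\delta=o(1).
\end{equation}
So bounded differences $\xi_i-\xi_j$, $i\ne j$, are within $o(1)$ of nonzero integers, and $F_{\lfloor N/2\rfloor}*\mu=1+o(1)$ uniformly. If $\xi_{j+1}-\xi_j\ge3/2$, then the value of this function at $x_j+2\pi/N$ would be at most
$$\frac12\sum_{l\in\Z\setminus\{0\}}\sinc^2(l/2)+o(1)=\frac12+o(1).$$
Hence all $|b_j|\le1/2$, and the terms $i=j+1$ in \eqref{sinc} prove the lemma.
\end{proof}

\subsection{The defect controls the distance}\label{sec:distance}
Rotate so that $x_0=0$ and the vertices of $R_N$ have arguments $2\pi j/N$. Put $p_j=h(x_j)-h^0(2\pi j/N)$. We measure the distance between the two polygons by
$$\cN^2=\min_{p=p'+p''}\frac1N\sum_j\Big(\delta b_j^2+|p'_j|^2+N^2|p'_{j+1}-p'_j|^2+n_\e^2|p''_j|^2\Big).$$

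\begin{lemma}\label{dist}
We have $\cN^2\lesssim\Delta+|\wh h(0)-\wh{h^0}(0)|^2+|\wh h(1)|^2$.
\end{lemma}
\begin{proof}
Let $\chi_0$ be smooth and even, equal to $1$ on $[-1/4,1/4]$ and supported in $[-1/2,1/2]$. Let $h^\flat$ have Fourier coefficients $\chi_0(k/N)\wh h(k)$. By \eqref{mu},
$$h(x_j)=h^\flat(x_j)+\wh u(0)\sum_iw_i\,\Omega(x_j-x_i),\qquad\Omega(x)=\sum_{|k|\ge2}\frac{1-\chi_0(k/N)}{k^2-1}e^{ikx}.$$
The same formula holds for $h^0$, with the constant $\wh{h^0}(0)$ in place of $h^\flat$. Summation by parts gives $N|\Omega(x)|+|\Omega'(x)|\lesssim(1+N|x|)^{-5}$. So the sum over $i$ differs from its value for $R_N$ by
$$O\Big(N^{-2}\sum_i(1+|i-j|)^{-4}(|a_i|+|b_i|)\Big).$$
By Lemma \ref{gaps} and the bound for the $a_i$, the mean square of this error over $j$ is $\lesssim N^{-4}\Delta/\delta=\Delta/n_\e^2$.

Split $h^\flat-\wh{h^0}(0)=h_1+h_2$, where $h_1$ contains the frequencies $|k|\le1/\be$, and take $p'_j=h_1(x_j)$. Since the $x_j$ are spaced at distances $\asymp1/N$, every trigonometric polynomial $g$ of degree at most $N$ satisfies
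$$\frac1N\sum_j|g(x_j)|^2\lesssim\|g\|_2^2,\qquad N\sum_j|g(x_{j+1})-g(x_j)|^2\lesssim\|g'\|_2^2.$$
Finally, $\sum_{2\le|k|\le N/2}\min(k^2,\be^{-2})|\wh h(k)|^2\lesssim\Delta$ by Lemma \ref{stable}.
\end{proof}

In particular, $\cN^2=o(\delta/N)$ by \eqref{small}.

\subsection{The final estimates}\label{sec:final}
Join $R_N$ to $P$ by polygons $P_\tau$, $0\le\tau\le1$, whose vertices move linearly in the coordinates $(\theta,y)$. Dots denote derivatives in $\tau$. With $r=1/(1-h)$, consider along this path the quantities
\begin{align*}
A_1&=\int\frac{r^2-1}2\,d\theta,&A_2&=\int\Big(\frac{r^2-1}2-h\Big)d\theta,\\
A_2^*&=\int\Big(\frac{r^3-1}3-h\Big)e^{-i\theta}d\theta,&A_3&=D-Q.
\end{align*}
The subscript is the order of vanishing in $h$.

\begin{lemma}\label{deriv}
For $d=1,2,3$ we have $|\dot A_d|\lesssim\delta^{(d-1)/2}\cN$ and $|\ddot A_d|\lesssim\delta^{(d-2)/2}\cN^2$. The bounds for $d=2$ also hold for $A_2^*$.
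\end{lemma}
\begin{proof}
Parametrize $\partial P_\tau$ by $t\in\T$ so that the $j$th vertex corresponds to $t=2\pi j/N$ and $\theta$ is piecewise linear in $t$. Then $\partial_t\theta=1+\tau b(t)$, where $b=b_j$ on the $j$th interval, and $|\dot\theta|\lesssim\|b\|_2\lesssim\cN/\sqrt\delta$. On a side of angular length $\ell$ with endpoint values $u_0,u_1$, and in the local coordinate $z\in[0,1]$,
$$u=\frac{u_0\sin((1-z)\ell)+u_1\sin(z\ell)}{\sin\ell}=(1-z)u_0+zu_1+\ell^2\,\Xi(z,\ell,u_0,u_1),$$
where $\Xi$ is smooth and vanishes for $z=0,1$.

Let $p(t)$ be the piecewise linear interpolant of the $p_j$, and let $e_j=|b_j|+|p_j|+|p_{j+1}|$. Regard $h$ as a function of $t$ and $\tau$. On the $j$th interval the functions $h-\tau p$, $\dot h-p$ and $\ddot h$ are $O(N^{-2})$, $O(N^{-2}e_j)$ and $O(N^{-2}e_j^2)$, respectively. Their $t$-derivatives satisfy the same bounds multiplied by $N$.

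For $|t-t'|\le\pi$ put
$$s=\frac{\theta(t)-\theta(t')}{\be}\asymp\frac{t-t'}{\be},\qquad q=\frac{h(t)-h(t')}{\be}.$$
Each summand in the definition of $\cN^2$ is at most $N\cN^2\le\delta$. Hence
\begin{equation}\label{sup}
|h|\lesssim\sqrt\delta,\qquad|q|\lesssim\sqrt\delta\,(1+|s|).
\end{equation}
Let $\tilde b$ be the sum of $|b(t)|$, $|b(t')|$ and the mean of $|b|$ between $t$ and $t'$. Then $|\dot s|\lesssim\tilde b|s|$ and $\ddot s=0$. The bounds above and Cauchy--Schwarz give
\begin{equation}\label{weights}
\iint\frac{e^{-cs^2}}{\be}\Big(\delta\tilde b^2+\dot h^2+\dot q^2+\sqrt\delta\,|\ddot h|+\sqrt\delta\,|\ddot q|\Big)dt\,dt'\lesssim\cN^2.
\end{equation}

By \eqref{graph}, the double integral in $A_3$ has the form
$$\frac1{\be}\iint\Theta\big(s,q,h(t)\big)\,(1+\tau b(t))(1+\tau b(t'))\,dt\,dt',$$
where
$$\Theta(s,q,h)=\frac{q^2\be^3}2\int_0^1\!\!\int_0^1\big[\kappa(\be s;h-z\be q,h-z'\be q)-\kappa(\be s)\big]dz\,dz'.$$
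In the range $|\be s|\le3\pi/2$ and \eqref{sup}, the formula for $\kappa$ shows that the derivatives of $\Theta$ of each fixed order are $O(e^{-cs^2})$, uniformly in $\e$. Moreover, $\Theta$ vanishes to third order at $(q,h)=0$. So a derivative of order at most two, in which $i$ differentiations fall on $(q,h)$, is $O(\delta^{(3-i)/2}e^{-cs^2})$. The chain rule and \eqref{weights} now give both bounds for this integral.

All remaining terms are single integrals of $F(h)(1+\tau b)\,dt$, possibly with a factor $e^{-i\theta}$, where $|F^{(i)}(h)|\lesssim\delta^{(d-i)/2}$ for $i\le2$. The same computation applies to them.
\end{proof}

As functions of the vertices, $A_1,A_2,A_3$ are invariant under rotations and under cyclic relabeling. At $R_N$, their partial derivatives in the angles are therefore equal and sum to zero, and their partial derivatives in the heights are equal. Hence
$$\dot A_d(0)=c_d\,\bar p,\qquad\bar p=\frac1N\sum_jp_j,$$
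where $c_d$ is the derivative in the direction $b=0$, $p\equiv1$. We have $c_1=2\pi+o(1)$. Lemma \ref{deriv}, applied to a small multiple of this direction, gives $|c_d|\lesssim\delta^{(d-1)/2}$.

Both polygons have area $\pi$, so $A_1(0)=A_1(1)$. By Rolle's theorem, $|\bar p|\lesssim\max|\ddot A_1|\lesssim\cN^2/\sqrt\delta$. The first variations are thus of second order, and Taylor's formula gives
$$|A_2(1)-A_2(0)|\lesssim\cN^2,\qquad|A_3(1)-A_3(0)|\lesssim\sqrt\delta\,\cN^2.$$
At both ends of the path, the conditions on area and barycenter read $2\pi\wh h(0)=-A_2$ and $2\pi\wh h(1)=-A_2^*$. Since $A_2^*(0)=0$, it follows that
$$|\wh h(0)-\wh{h^0}(0)|\lesssim\cN^2,\qquad|\wh h(1)|\lesssim\sqrt\delta\,\cN.$$
Lemma \ref{dist} therefore improves to $\cN^2\lesssim\Delta$. Using $Q_+(h^0)=(1-\wh{h^0}(0))^2q_N$, we conclude that
\begin{align*}
0\ge D(P)-D(R_N)={}&\Delta+q_N\big[(1-\wh h(0))^2-(1-\wh{h^0}(0))^2\big]\\
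&+\lambda_0\big[\wh h(0)^2-\wh{h^0}(0)^2\big]+A_3(1)-A_3(0)\\
\ge{}&(c-C\sqrt\delta)\,\cN^2.
\end{align*}
Since $\delta\le N^{-2}$, this forces $\cN=0$ for large $N$. Thus $P=R_N$. Together with \eqref{gap}, this proves the Main Result. \qed

\section{Small $N$}\label{sec:small}
The cases $N=3,4$ are covered by \cite{BCT}. For $5\le N<N_0$ we have no proof. The one-dimensional inequality of Proposition \ref{model} holds for every number of points. We need $N$ to be large when we replace the polygon by its linearization at the disc. It is natural to expect the theorem to hold for all $N$. By the counterexamples in \cite{BBF}, a proof would have to use more about the Gaussian than its monotonicity. In our argument that additional information is the mixture formula \eqref{mixture}.

\end{document}
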